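\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\thf}{\tfrac12}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title[Non-vanishing of four sevenths on GL(3)]{Non-vanishing of four sevenths of\\ the central $L$-values on GL(3)}
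\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $L(\frac12,\phi)\neq0$ for at least $4/7$ of the Hecke--Maass cusp forms $\phi$ for $SL(3,\mathbb Z)$, counted without weights. In a generic spectral window of radius $T^\theta$ at height $T$ we obtain the harmonic proportion $(2+2\theta)/(5+2\theta)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mollified moments are the usual way to show that many central values in a family are non-zero; see for instance Iwaniec--Sarnak \cite{IS} and Kowalski--Michel \cite{KM}. Huang, Liu and Xu \cite{HLX} brought the method to Maass forms for $SL(3,\mathbb Z)$. With a mollifier of length below $T^{11/78}$, they proved non-vanishing for an unspecified positive proportion of the forms in a generic window at height $T$, counted with harmonic weights. Sun and Wang \cite{SW} used related moments for a zero-density estimate. In the different family of forms of large prime level, Wang and Wang \cite{WW} recently obtained the harmonic proportion $1/2$. In this paper we return to level one, allow a mollifier of length almost $T^2$, and remove the harmonic weights without loss.

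Let $\{\phi_j\}$ be an orthogonal basis of Hecke--Maass cusp forms for $SL(3,\mathbb Z)$, with coefficients $A_j(m,n)$, $A_j(1,1)=1$, and Langlands parameters $\mu_j$. Put $L(s,\phi_j)=\sum_nA_j(1,n)n^{-s}$. The Weyl group $\cW$ acts by permutations on $\mathfrak a=\{t\in\mathbb R^3:t_1+t_2+t_3=0\}$.

\begin{theorem}\label{thm:natural}
Let $\Omega\subset\mathfrak a$ be bounded, $\cW$-invariant and Jordan measurable, with positive area. Then
\[
\liminf_{T\to\infty}\frac{\#\{j:\Im\mu_j\in T\Omega,\ L(\thf,\phi_j)\neq0\}}{\#\{j:\Im\mu_j\in T\Omega\}}\geq\frac47.
\]
\end{theorem}

For short windows we keep the setting of \cite{HLX}. To $\mu=(\mu_1,\mu_2,\mu_3)$ attach $\nu_k=(\mu_k-\mu_{k+1})/3$, with indices modulo $3$. Let $\mu_0=it_0\in i\mathfrak a$ be generic, that is, $|\mu_{0,k}|\asymp|\nu_{0,k}|\asymp T$ for all $k$. Let $M=T^\theta$ with $0<\theta<1$ fixed. For a large fixed $A$ and $\psi(\mu)=\exp(\mu_1^2+\mu_2^2+\mu_3^2)$ put
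\[
h_{T,M}(\mu)=P(\mu)^2\Big(\sum_{\sigma\in\cW}\psi\Big(\frac{\sigma(\mu)-\mu_0}{M}\Big)\Big)^2,\qquad
P(\mu)=\prod_{0\le n\le A}\prod_{k=1}^3\frac{\nu_k^2-(1+2n)^2/9}{|\nu_{0,k}|^2},
\]
and let $\cN_j=\|\phi_j\|^2\prod_k\cos(\frac32\pi\nu_{j,k})$.

\begin{theorem}\label{thm:window}
Let $c_\theta=(2+2\theta)/(5+2\theta)$. As $T\to\infty$ we have, uniformly in $\mu_0$,
\[
\sum_{L(\frac12,\phi_j)\neq0}\frac{h_{T,M}(\mu_j)}{\cN_j}\geq(c_\theta-o(1))\sum_j\frac{h_{T,M}(\mu_j)}{\cN_j}.
\]
\end{theorem}

\begin{remark}
Both theorems are unconditional. We have $c_\theta>2/5$ always, and $c_\theta>1/2$ for $\theta>1/2$. The true proportion is expected to be $1$, and we do not prove this. As $\theta\to1$, the estimates of \S\,\ref{sec:w6} and \S\,\ref{sec:dual} both stop at mollifier length $T^2$.
\end{remark}

We now deduce Theorem \ref{thm:window} from two propositions. Write $\lambda(m)=A_\pi(1,m)$ for the Hecke eigenvalues of a cusp form or Eisenstein series $\pi$, and $\langle\,\cdot\,\rangle$ for the Sato--Tate mean. Fix $Z\geq2$ and $0<\delta<1/2$, and set $L=T^\Lambda=T^{1-\delta}M$. Define
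\[
X=L(\thf,\pi)\cM,\qquad
\cM=\prod_{p\le Z}L_p(\thf,\pi)^{-1}\sum_{\ell}\frac{x_\ell\lambda(\ell)}{\ell^{1/2}},
\]
where $x_\ell=\mu(\ell)\log(L/\ell)/\log L$ if $\ell\le L$ has no prime factor $p\le Z$, and $x_\ell=0$ otherwise. Let $w\geq0$ be a fixed polynomial in the $\lambda(p)$ and $\bar\lambda(p)$ with $p\le Z$.

In \S\,\ref{sec:KTF} we define a positive functional $\E$. It is the average over the whole spectrum with weight $h_{T,M}/\cN$, normalized by a quantity $\cH\asymp T^3M^2$, after a part of mass $o(1)$ has been removed.

\begin{proposition}\label{prop:second}
We have $\E[w|X|^2]=\langle w\rangle(1+3/\Lambda)(1+O(Z^{-1}))+o(1)$.
\end{proposition}

\begin{proposition}\label{prop:first}
We have $\E[wX]=\langle w\rangle+o(1)$ and $\E[wX^2]=\langle w\rangle(1+O(Z^{-1/2}))+o(1)$.
\end{proposition}

The $O$-constants here are absolute. The function $(1-c\Re X)^2$ is non-negative, and equals $1$ wherever the central value vanishes. Take $c=2\Lambda/(2\Lambda+3)$, expand $\E[w(1-c\Re X)^2]$, and drop the Eisenstein series by positivity. Using \eqref{eq:mass} below, and letting $Z\to\infty$ and $\delta\to0$, we get
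\begin{equation}\label{eq:vanish}
\frac1{\cH}\sum_{L(\frac12,\phi_j)=0}\frac{h_{T,M}(\mu_j)}{\cN_j}w(\phi_j)\le(1-c_\theta)\langle w\rangle+o(1).
\end{equation}
The case $w=1$ is Theorem \ref{thm:window}. The propositions are proved in \S\,\ref{sec:second} and \S\,\ref{sec:first}. In \S\,\ref{sec:weights} we deduce Theorem \ref{thm:natural} from \eqref{eq:vanish}.

\begin{remark}
Using $\Re X$ amounts to the two-piece mollifier of Michel--VanderKam \cite{MV}. On GL(3) it appears in \cite{WW}, together with the inverse Euler factors and an unbalanced formula for $L(\frac12,\pi)^2$. The use of the GL(1) large sieve on the long Weyl element goes back to Young \cite{Y} and Blomer--Buttcane \cite{BB2}. The new ingredients are the operator bounds of \S\,\ref{sec:weightfn}, the refined large sieve of \S\,\ref{sec:bilinear}, and Proposition \ref{prop:var}.
\end{remark}

We write $U\la V$ for $U\ll T^\ve V$, and $U\approx V$ for $U\la V\la U$. A quantity is \emph{negligible} if it is $O(T^{-B})$ with $B$ as large as we wish. The letter $C$ denotes large constants. The letter $W$ denotes smooth functions supported in a fixed compact subset of $(0,\infty)$, with $W^{(j)}\la1$.

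\section{Preliminaries}

\subsection{Hecke eigenvalues and $L$-functions}

Put $\Gamma_0(s)=2(2\pi)^{-s}\Gamma(s)\cos\frac{\pi s}2$, and define $\Gamma_1$ in the same way with the sine. The index is read modulo $2$, and $\Gamma_\iota(s)\Gamma_\iota(1-s)=1$. The functional equation is
\begin{equation}\label{eq:FE}
L(1-s,\pi)=L(s,\tilde\pi)\prod_k\Gamma_0(s-\mu_k).
\end{equation}
The sign of $\mu$ matters here: minimal Eisenstein series have $L(s,\pi)=\prod_k\zeta(s+\mu_k)$, as in \cite[\S\,2.2]{HLX}. We write $\rho=\prod_k\Gamma_0(\frac12-\mu_k)$.

The $A(p^a,p^b)$ are the irreducible characters of $SL(3,\mathbb C)$, so the $A(n,m)$ are orthonormal for $\langle\,\cdot\,\rangle$. Also
\begin{equation}\label{eq:Hecke}
\lambda(m)\bar\lambda(n)=\sum_{c\mid(m,n)}A(n/c,m/c),
\end{equation}
so the products $\lambda(m)\bar\lambda(n)$ form a second basis of the Hecke algebra.

\begin{lemma}\label{lem:Hecke}
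Let $(a_i)$ and $(b_j)$ be tuples of positive integers of bounded length. Write $a=\prod a_i$, and likewise $b,r,s$. Then
\[
\prod_i\lambda(a_i)\prod_j\bar\lambda(b_j)=\sum_{r_i\mid a_i,\ s_j\mid b_j}\ \sum_{\alpha,\beta\geq1}\gamma(\mathbf r,\mathbf s,\alpha,\beta)\,\lambda(\alpha a/r)\,\bar\lambda(\beta b/s),
\]
where $\gamma$ is multiplicative and $|\gamma|\le d(rs)^{O(1)}$. Moreover $\gamma=0$ unless $rs$ is squarefull and
\[
\alpha^2\beta=r^2s/c_1^3,\qquad\alpha\beta^2=rs^2/c_2^3
\]
for some integers $c_1,c_2$ with $r_i\mid c_1$ and $s_j\mid c_2$ for all $i,j$.
\end{lemma}

\begin{proof}
It suffices to work at one prime $p$, where the left side is the character of a tensor product. Let $m(\xi_1,\xi_2)$ be the multiplicity of the constituent whose highest weight is the top weight minus $\xi_1$ times the first and $\xi_2$ times the second simple root. Put $c_1=p^{\xi_1}$ and $c_2=p^{\xi_2}$. By \eqref{eq:Hecke}, the coefficient of $\lambda(ac_2/c_1^2)\bar\lambda(bc_1/c_2^2)$ is $m(\xi_1,\xi_2)-m(\xi_1-1,\xi_2-1)$ when both arguments are integers. Take it to be $0$ otherwise, and define $\gamma$ by M\"obius inversion of this coefficient in the $a_i$ and $b_j$, for fixed $c_1,c_2$.

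All claims but the last divisibilities are then clear. For those we show that the coefficient is independent of $e=v_p(a_i)$ once $e\geq\xi_1$. Let $V$ be the tensor product of the other factors, and let $E_1,E_2$ be the raising operators. By \cite{PRV}, $m(\xi_1,\xi_2)$ is the dimension of the common kernel of $E_1^{e+1}$ and $E_2$ on the weight space of $V$ lying $(\xi_1,\xi_2)$ below the top. The first operator is zero there if $e\geq\xi_1$. Finally, if $m(\xi_1-1,\xi_2-1)\neq0$, then this constituent already occurs for $e=\xi_1-1$. Hence $ac_2/c_1^2$ is an integer for every $e\geq\xi_1$. The argument for $b_j$ is the same.
\end{proof}

In particular the sum of $|\gamma|(rs)^{-1/2}$ over all terms with $rs\le T^C$ is $\la1$.

\subsection{The Kloosterman sums}

For $D_1\mid D_2$ let
\[
\tilde S(n_1,n_2,m_1;D_1,D_2)=\sum_{\substack{C_1\,(D_1),\ C_2\,(D_2)\\(C_1,D_1)=(C_2,D_2/D_1)=1}}e\Big(\frac{n_2\bar C_1C_2+n_1C_1}{D_1}+\frac{m_1\bar C_2}{D_2/D_1}\Big).
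\]
The sum for the long Weyl element \cite{BFG} is
\[
S(n_1,m_2,m_1,n_2;D_1,D_2)=\sum e\Big(\frac{n_1B_1+m_1B_1'}{D_1}+\frac{m_2B_2+n_2B_2'}{D_2}\Big).
\]
Here $B_i,C_i$ run modulo $D_i$, subject to $(B_i,C_i,D_i)=1$ and $D_1C_2+B_1B_2+D_2C_1\equiv0\ (D_1D_2)$. The $B_i'$ are determined by
\begin{equation}\label{eq:Bprime}
B_1B_1'\equiv D_2,\quad C_1B_1'\equiv-B_2\ (D_1),\qquad B_2B_2'\equiv D_1,\quad C_2B_2'\equiv-B_1\ (D_2).
\end{equation}
The sum over $C_1,C_2$ does not depend on the representatives $B_1,B_2$. Changing the signs of $C_1,B_2,C_2$ shows that $S(m,-1,1,n;\cdot)=S(m,1,1,-n;\cdot)$. The next formula is a case of the decomposition of K{\i}ral--Nakasuji \cite{KN}; we include a proof.

\begin{lemma}\label{lem:KN}
With $d_i=D_i/f$, $h_1=(d_2+d_1x)/f$ and $h_2=(d_1+d_2\bar x)/f$, we have
\[
S(m,1,1,n;D_1,D_2)=\sum_{f\mid(D_1,D_2)}f\sums_{\substack{x\,(f)\\ f\mid d_2+d_1x}}S(m,h_1;d_1)S(n,h_2;d_2).
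\]
\end{lemma}

\begin{proof}
Let $f=(B_1,D_1)$. Then $(C_1,f)=1$, so $f\mid D_2$. Choose $B_1=fb$ with $(b,D_1D_2)=1$. Let $B_2$ run modulo $fd_1d_2$, which counts each term $d_1$ times. Put $C_1=-x$ and $C_2=-bc$. The conditions become $(c,d_2)=1$ and $B_2\equiv d_1c+d_2\bar bx$. By \eqref{eq:Bprime} we have $B_1'\equiv\bar bd_2+d_1c\bar x$ and $B_2'\equiv f\bar c$. So the phase is
\[
\frac{mb}{d_1}+\frac{\bar b(d_2+d_1x)}{fd_1}+\frac{c(d_1+d_2\bar x)}{fd_2}+\frac{n\bar c}{d_2}.
\]
It depends on $x$ only modulo $f$, which cancels the overcounting. Now sum over $c$ modulo $fd_2$, and then over $b$.
\end{proof}

\subsection{The Kuznetsov trace formula}\label{sec:KTF}

We use Buttcane's formula \cite{Bu}, as stated in \cite[\S\,3.4]{BB1}. Let $\cH\asymp T^3M^2$ be its diagonal term for $h_{T,M}$. Let $\mathfrak m$ be the spectral measure on the chamber of $t_0$, normalized by $\int h_{T,M}(it)\dd\mathfrak m=1$. Near $t_0$ its density is $\asymp M^{-2}$. For an admissible $\cW$-invariant test function $G$,
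\begin{multline}\label{eq:KTF}
\frac1\cH\int\overline{A_\pi(m_1,m_2)}A_\pi(n_1,n_2)\frac{G(\mu_\pi)}{\cN(\pi)}\dd\pi=\delta_{m_1,n_1}\delta_{m_2,n_2}\int G\dd\mathfrak m\\
+\sum_{\epsilon=\pm1}\sum_{\substack{D_2\mid D_1\\m_2D_1=n_1D_2^2}}\frac{\tilde S(-\epsilon n_2,m_2,m_1;D_2,D_1)}{D_1D_2}\Phi_4\Big(\frac{\epsilon m_1m_2n_2}{D_1D_2}\Big)\\
+\sum_{\epsilon=\pm1}\sum_{\substack{D_1\mid D_2\\m_1D_2=n_2D_1^2}}\frac{\tilde S(\epsilon n_1,m_1,m_2;D_1,D_2)}{D_1D_2}\Phi_5\Big(\frac{\epsilon n_1m_1m_2}{D_1D_2}\Big)\\
+\sum_{\epsilon_1,\epsilon_2=\pm1}\sum_{D_1,D_2}\frac{S(\epsilon_2n_2,\epsilon_1n_1,m_1,m_2;D_1,D_2)}{D_1D_2}\Phi_6\Big(-\frac{\epsilon_2m_1n_2D_2}{D_1^2},-\frac{\epsilon_1m_2n_1D_1}{D_2^2}\Big).
\end{multline}
The left side runs over cusp forms and Eisenstein series, and $\cN(\pi)>0$. We call the last three sums the $w_4$, $w_5$ and $w_6$ terms. The function $\Phi_4(y)$ is a linear combination, with constant coefficients, of
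\[
\sgn(y)^\iota\int|y|^{-s}\int G\prod_k\Gamma_\iota(s-it_k)\dd\mathfrak m(t)\dd s,\qquad\iota=0,1.
\]
For $\Phi_5$ replace $t_k$ by $-t_k$ in the product.

To describe $\Phi_6$, put $a_k=\frac\pi2(s_1-\mu_k)$, $b_k=\frac\pi2(s_2+\mu_k)$ and $\sigma=a_k+b_k$. By an elementary trigonometric identity, the $\cW$-average of the factor $24\pi^2S^{\epsilon_1\epsilon_2}(s,\mu)$ in \cite[\S\,3.3]{BB1} is
\[
\frac{\prod\cos a_k\cos b_k-\epsilon_1\epsilon_2\prod\sin a_k\sin b_k}{\cos\sigma}+\frac{\epsilon_1\prod\sin a_k\cos b_k+\epsilon_2\prod\cos a_k\sin b_k}{\sin\sigma}
\]
(compare \cite{BB2}). So $\Phi_6$ is a linear combination of the integrals $\sgn(y_1)^{\iota_1}\sgn(y_2)^{\iota_2}\iint\Psi|y_1|^{-s_1}|y_2|^{-s_2}\dd s$, where
\begin{equation}\label{eq:Psi}
\Psi=\Gamma_{\iota_1+\iota_2}(1-s_1-s_2)\int G\prod_k\Gamma_{\iota_1}(s_1-it_k)\Gamma_{\iota_2}(s_2+it_k)\dd\mathfrak m(t).
\end{equation}

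A \emph{weight} is a smooth function $g$ on $\mathfrak a$, supported in $\|t-t_0\|\la M$, whose derivatives of order $j$ are $\la M^{-j}$. We extend it by $\cW$-symmetry, and by zero to non-tempered parameters. Suppose that $G=g$ or $G=g\rho^2$, and that the indices are $T^{O(1)}$. Then \eqref{eq:KTF} holds with a negligible error, with the sums restricted to $D_i\le T^C$.

Indeed, the Fourier transform of $G/P^2$ is negligible and rapidly decreasing outside a fixed ball. Truncating it smoothly, inverting, and multiplying by $P^2$ gives an admissible function which is negligibly close to $G$ on the spectrum. For this function we truncate the moduli by the contour shift of \cite[Lemma 1]{BB1}. In the remaining terms we return to $G$.

Let $g_0$ be the weight obtained from $h_{T,M}$ by smoothly cutting off the points farther than $M\log T$ from $t_0$, and those within $M/\log T$ of the six lines $3t_it_j+2t_k^2=0$, where $\{i,j,k\}=\{1,2,3\}$. Define $\E[F]=\cH^{-1}\int Fg_0\cN^{-1}\dd\pi$.

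For bounded indices the Kloosterman terms are negligible, by \eqref{eq:BB9} and Lemma \ref{lem:w4}. The Eisenstein series then contribute $\la T^{-2}$, by \cite[\S\,3.4]{HLX}. Hence
\begin{equation}\label{eq:mass}
\E[w]=\langle w\rangle+o(1),\qquad\frac1\cH\sum_j\frac{h_{T,M}(\mu_j)}{\cN_j}w(\phi_j)=\langle w\rangle+o(1),
\end{equation}
and replacing $h_{T,M}$ by $g_0$ changes the left side of \eqref{eq:vanish} by $o(1)$.

We mostly apply \eqref{eq:KTF} to $\lambda(m)\bar\lambda(n)$. The $w_6$ term then involves $S(\pm m,1,1,\pm n;D_1,D_2)$, and the $w_4$ term is
\begin{equation}\label{eq:w4}
\sum_\pm\sum_{d\geq1}\frac1{nd^2}\sums_{c\,(nd)}S(\bar c,1;d)\,e\Big(\mp\frac{mc}{nd}\Big)\Phi_4\Big(\pm\frac m{nd^3}\Big).
\end{equation}
In the $w_5$ term the argument is $\pm n/(md^3)$, and the coefficient has period $md$ in $n$.

\subsection{The weight functions}\label{sec:weightfn}

All arguments $|y|$ and $|y_i|$ will lie between fixed powers of $T$. We take $s=\eta+i\tau$, $s_1=\eta+i\tau_1$ and $s_2=\eta-i\tau_2$, with $\eta>0$ arbitrarily small. The range $\max|\tau_i|>T^C$ may be removed smoothly. Indeed, it is trivially small if $\min|\tau_i|>\max|\tau_i|^{1/2}$, and otherwise we integrate by parts in the larger variable. We remove $|\tau|>T^C$ in the same way.

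We write $\|\Psi\|$ for the norm of $\Psi(\tau_1,\tau_2)$ as an integral operator on $L^2(\mathbb R)$. The \emph{transform} of a part of $\Psi$ is the corresponding part of $\Phi_6$.

We integrate by parts repeatedly, in the form of \cite[Lemma 2]{BB1}. Let $0<\sigma<1$. By Stirling's formula, $\Gamma_\iota(\sigma+ix)\ll(1+|x|)^{\sigma-1/2}$, and for large $|x|$ its phase has derivative $\log|x/2\pi|$. For $1+|x|\le Y$ we also have, with a negligible error,
\begin{equation}\label{eq:trunc}
\Gamma_\iota(\sigma+ix)=2\int_0^\infty\cos\Big(2\pi u-\frac{\pi\iota}2\Big)\omega\Big(\frac u{T^\ve Y}\Big)u^{\sigma+ix-1}\dd u\qquad(\iota=0,1),
\end{equation}
where $\omega$ is a bump function equal to $1$ near $0$. This lets us treat such a factor as having phase derivative at most $\log(T^\ve Y)$, even near $x=0$.

For $G=g$, \cite[Lemma 9]{BB1} says that $\Phi_6(y)$ is negligible unless
\begin{equation}\label{eq:BB9}
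|y_1^2y_2|\ga T^6\quad\text{and}\quad|y_1y_2^2|\ga T^6.
\end{equation}
It is stated there for $P^2$ times a Gaussian of width $T^\ve$. Up to a negligible error, any weight is a superposition of these, as one sees by dividing the Fourier transform of $g/P^2$ by a Gaussian.

Put $V_i=T+|\tau_i|$, $u_{i,k}=M+|\tau_i-t_{0,k}|$ and $U_i=\min_ku_{i,k}$. Let $\partial_{kl}=\partial/\partial t_k-\partial/\partial t_l$. For both $G=g$ and $G=g\rho^2$, the kernel $\Psi$ is negligible unless
\begin{equation}\label{eq:ratio}
u_{1,k}/V_1\approx u_{2,k}/V_2\qquad(k=1,2,3).
\end{equation}
Suppose, say, that the right side exceeds the left by a power of $T$. Then $\tau_1$ is within $o(T)$ of $t_{0,k}$, and $|\tau_2-t_k|\asymp u_{2,k}$. Some $l\neq k$ has $|\tau_i-t_l|\asymp V_i$ for both $i$. Apply \eqref{eq:trunc} to $\Gamma_{\iota_1}(s_1-it_k)$. The derivative $\partial_{kl}$ of the phase is then at least $\log(T^{-\ve}u_{2,k}V_1/(u_{1,k}V_2))\gg\log T$. This proves the claim.

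\begin{lemma}\label{lem:w4}
Let $G=g$. Up to a negligible error, $\Phi_4(y)$ is a sum over dyadic $V\ga TM$ of integrals over $|\tau|\asymp V$, with integrand $\la V^{-3/2}$. Each is negligible unless $|y|\approx V^3$. The same holds for $\Phi_5$.
\end{lemma}

\begin{proof}
Let $V=T+|\tau|$. The argument for \eqref{eq:ratio} lets us assume $|\tau-t_k|\ga V$ for all $k$. Two of the numbers $\tau-t_k$ have the same sign, and the corresponding $\partial_{kl}$ of the phase has size $\approx T/V$. Each further derivative gains $T^{1-\ve}$. So we may assume $T/V\la1/M$. The condition on $y$ follows by integrating by parts in $\tau$.
\end{proof}

\begin{lemma}\label{lem:w6}
Let $G=g$. Up to a negligible error, $\Psi$ is a sum of $\la1$ pieces. Each lives on a product of intervals $J_1\times J_2$ on which $U_i,V_i$ have constant order of magnitude, with $|J_i|\ll U_i$ and $U_1/V_1\approx U_2/V_2$. Put
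\[
\kappa=\min\Big(\frac1{TM},\frac{U_1+U_2}{V_1V_2}\Big).
\]
Call a piece \emph{inner} if $U_1,U_2\le cT$ for a small constant $c$, and \emph{outer} otherwise. Each piece, again denoted $\Psi$, has the following properties.
\begin{itemize}
\item[(i)] It is supported on $|\tau_1-\tau_2|\la\kappa V_1V_2$, and
\[
\|\Psi\|\la\kappa(U_1U_2)^{-1/2},\qquad|\Psi|\la\kappa^{1/2}(U_1U_2V_1V_2)^{-1/2}.
\]
\item[(ii)] Its transform is negligible unless $|y_1/y_2|\approx(V_1/V_2)^3$ and $|y_1y_2|\ga T^4$.
\item[(iii)] If it is outer, its transform is negligible unless $|y_1y_2|\ga V_1V_2\kappa^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a smooth partition of unity in $\tau_i$ at a small multiple of the scale $U_i$. Discard the pieces that violate \eqref{eq:ratio}. On the others, $|\tau_1-\tau_2|\la U_1+U_2$.

Let $r_k=(\tau_1-t_k)/(\tau_2-t_k)$. There are $k\neq l$ such that $r_kr_l>0$ and $|\tau_i-t_k|,|\tau_i-t_l|\ga V_i$. This follows from the pigeonhole principle if $U_1\ga V_1$. Otherwise $\tau_1$ and $\tau_2$ are close to the same coordinate of $t_0$, and we take the other two. The derivative $\partial_{kl}$ of the phase is $-\log(r_k/r_l)$, and
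\[
\frac{r_k}{r_l}-1=\frac{(\tau_1-\tau_2)(t_k-t_l)}{(\tau_2-t_k)(\tau_1-t_l)}.
\]
So it has size $\approx T|\tau_1-\tau_2|/(V_1V_2)$, and each further derivative gains $T^{1-\ve}$. Hence $\Psi$ is negligible unless this size is $\la1/M$. We may therefore insert $\omega((\tau_1-\tau_2)/\Delta)$, with $\Delta=T^\ve\kappa V_1V_2$.

By the second derivative test on dyadic ranges, the Fourier transform of $\Gamma_\iota(1-2\eta-ix)\omega(x/\Delta)$ is $\la\Delta$. So convolution with this function has norm $\la\Delta$. For fixed $t$, the other factors in \eqref{eq:Psi} depend on $\tau_1$ and $\tau_2$ separately. Cauchy's inequality in $t$ and the bound
\[
\int|g|\prod_k(1+|\tau_i-t_k|)^{-1}\dd\mathfrak m\la U_i^{-1}V_i^{-2}
\]
now give (i).

For (ii), let $k$ minimize $u_{1,k}$, take $l\neq k$, and integrate by parts along $\partial_{\tau_1}+\partial_{\tau_2}+\partial_{kl}$. This vector field fixes $\tau_i-t_k$ and $\tau_1-\tau_2$. The phase has derivative $\log|V_1^3y_2/(V_2^3y_1)|+O(\ve\log T)$, which gives the first condition. The second is inherited from \eqref{eq:BB9}, because the cutoffs in $\tau_i$ act by convolution in $\log|y_i|$ at a scale $O(1/M)$.

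For (iii) we may assume $U_1\asymp V_1$. Apply \eqref{eq:trunc} to $\Gamma_{\iota_1+\iota_2}(1-s_1-s_2)$ and integrate by parts in $\tau_1$. This gives $|y_1|\ga V_1^3/\Delta$, and (ii) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:root}
Let $G=g\rho^2$, with $g$ supported in the support of $g_0$. Then $\int G\dd\mathfrak m$, $\Phi_4$ and $\Phi_5$ are negligible. Up to a negligible error, $\Psi$ is a sum of four pieces. Each lives on a product of intervals $J_1\times J_2$, whose lengths we now call $U_1,U_2\ll T$, with $|\tau_2|\asymp T$ on $J_2$. Its transform is negligible unless $|y_1|\asymp|y_2|\asymp T^2$, and
\[
\|\Psi\|\la\min\big(T^{-3/2}M^{-1},\ M^{-2}(U_1U_2)^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
By genericity, $|\log|t_k/t_l||\gg1$ for $k\neq l$. This disposes of $\int G\dd\mathfrak m$, and of the range where $\tau_1,\tau_2$ are close to the same coordinate of $t_0$. By \eqref{eq:ratio} we may thus assume $|\tau_i-t_k|\ga V_i$ for all $i,k$.

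\emph{Stationary points.} Cut $g$ smoothly into cells of diameter $R=\min(M,T^{1/2})$. The gradient of the phase is $-(\log|t_k^2r_k|)_k$ modulo $(1,1,1)$. So a cell with centre $t$ contributes negligibly unless, for some $r$, the M\"obius map $x\mapsto r(x-\tau_1)/(x-\tau_2)$ sends each $t_k$ to $\pm t_k^{-2}(1+O(T^\ve/R))$. These three values are well separated. Hence, after rescaling by $T$, they determine the map up to $O(T^\ve/R)$.

There are four sign patterns up to a common sign. For each, let $\tau_1(t)$ and $\tau_2(t)$ be the zero and the pole of the exact solution, and put
\[
Y_i(t)=|\tau_1(t)-\tau_2(t)|^{-1}\prod_k|\tau_i(t)-t_k|.
\]
Let $e_2,e_3$ be the elementary symmetric functions of $t$. If the signs are equal, then $t_k^3+e_2t_k-e_3=0$ gives
\begin{equation}\label{eq:equal}
\tau_1=0,\qquad\tau_2=e_3/e_2,\qquad Y_1=|e_2|,\qquad Y_2=\tau_2^2.
\end{equation}
If the third sign, say, differs from the others, put $\xi=t_1t_2/t_3^2$. Solving the linear system gives
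\begin{equation}\label{eq:unequal}
\tau_1=-\frac{2t_3}\xi,\quad\tau_2=\frac{\xi(\xi-2)t_3}{\xi^2-\xi+2},\quad\frac{Y_1}{\tau_1^2}=\frac{|\xi^3+\xi^2+4|}4,\quad\frac{Y_2}{\tau_2^2}=\frac{|\xi(\xi+2)|}{(\xi-2)^2}.
\end{equation}
Here $\xi<1/4$ is bounded, and by genericity it stays away from $0$, $-2$ and $1/4$.

In every case $\tau_1\ll T$ and $|\tau_2|\asymp T$, and the five points $t_k,\tau_i$ are $\gg T$ apart. In particular neither the zero nor the pole is near infinity. So the phases of $\Phi_4$ and $\Phi_5$ are never close to stationary in $t$, and these functions are negligible.

The kernel of a cell is now localized at $\tau_i=\tau_i(t)+O(T^{1+\ve}/R)$. Integrating by parts in $\tau_i$ localizes its transform at $4\pi^2|y_i|=Y_i(t)(1+O(T^\ve/R))$. As in Lemma \ref{lem:w6}(i), its norm is $\la T^{-2}R^2/M^2$. If $M\le T^{1/2}$ there are $\la1$ cells, and we are done.

\emph{Almost orthogonality.} Let $M>T^{1/2}=R$, and fix a sign pattern. Then $U_i\la M$. Up to a negligible error, the operator of a cell is unchanged if we compose it on either side with the projections to its ranges of $\tau_i$ and of $\log|y_i|$. Suppose that, for $i=1,2$, any box of size $R\times R^{-1}$ contains the point $(\tau_i(t),\log Y_i(t))$ for $\la n$ cells. Then Plancherel's theorem and Cauchy's inequality give $\|\Psi\|\la n/(TM^2)$.

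Since $Y_i$ is homogeneous of degree $2$, we can always take $n=M/R$. This gives the first bound. In case \eqref{eq:unequal}, $(t_3,\xi)$ are local coordinates. The $\xi$-derivative of $Y_i/\tau_i^2$ has size $\asymp|3\xi+2|$, which is $\ga M/T$ on the support of $g_0$. So the preimage of a box has area $\la T^2/M$, and we can take $n=T/M$. This gives the second bound.

In case \eqref{eq:equal} the second bound follows from the first, once we show that $|\tau_1|\la T/M$ may be assumed. Put $v=e_3/e_2$. We may already restrict smoothly to $|\tau_1|,|\tau_2-v|\la T^{1/2}$. Differentiate at unit speed along a level curve of $v$. Since $\prod_k(v-t_k)=v^3$ is constant on it, the phase has derivative
\[
\sum_k\dot t_k\Big(\frac{\tau_1}{t_k}+\frac{v-\tau_2}{t_k-v}\Big)+O(T^{\ve-1})=\tau_1\frac{\dot e_2}{e_2}+O(T^{\ve-1}).
\]
Here $|\dot e_2/e_2|\asymp1/T$, and each further derivative gains a factor $T$. So $\Psi$ is negligible unless $|\tau_1|\la T/M$.
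\end{proof}

\subsection{Bilinear forms}\label{sec:bilinear}

Consider the $w_6$ term of $\sum a_1(m)a_2(n)\lambda(m)\bar\lambda(n)$, where $m\asymp N_1$ and $n\asymp N_2$. Apply Lemma \ref{lem:KN}, restrict to $Q_i\le d_i<2Q_i$, and put $Q=\min(Q_1,Q_2)$. Then
\begin{equation}\label{eq:y}
|y_1|\asymp\frac{N_1Q_2}{fQ_1^2},\qquad|y_2|\asymp\frac{N_2Q_1}{fQ_2^2}.
\end{equation}
We absorb the factors $(m/N_i)^{-\eta}$ into the sequences. The signs of $m$ and $\tau$ will play no role. Put
\[
F_i=\sum_ma_i(m)m^{-i\tau}S(m,h_i;d_i),\qquad\cS_i=\frac1{Q_1+Q_2}\sum_{d_1,d_2,x}\int_{J_i}|F_i|^2\dd\tau.
\]
By Cauchy's inequality and $\sum1/f\la1$, a piece $\Psi$ contributes $\la\max E$, where
\begin{equation}\label{eq:E}
E^2=\|\Psi\|^2Q^{-2}\cS_1\cS_2.
\end{equation}
The maximum is over those $f,Q_1,Q_2$ for which the transform is not negligible on the range \eqref{eq:y}.

\begin{lemma}\label{lem:sieve}
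Let all parameters lie between fixed powers of $T$, and let $1+|\tau|\ll V_i$ on $J_i$.
\begin{itemize}
\item[(i)] We always have $\cS_i\la(Q_i^2U_i+N_i)\|a_i\|_2^2$.
\item[(ii)] Suppose that $a_i$ is supported on multiples of $\beta$, that $a_i(\beta k)=d(ck)k^{-1/2}W(k/K)$, and that $|\tau|\asymp T$ on $J_i$. Then $\cS_i\la Q_i^2U_i+Q_iT$.
\item[(iii)] Suppose that $a_i(m)=\sum_{\alpha k\ell=m,\ \ell\asymp L_i}\xi_\ell(k\ell)^{-1/2}W(k/K_i)$ with $|\xi_\ell|\ll1$, so that $N_i=\alpha K_iL_i$. Let $F_i^0$ be the zero frequency of $F_i$ under Poisson summation in $k$, and let $F_i^*=F_i-F_i^0$. Then $F_i^0$ is negligible unless $|\tau|\la1$, and $F_i^*$ is negligible unless $K_i\la Q_iV_i$. The corresponding mean squares satisfy
\[
\cS_i^0\la\frac{N_iQ^2}{Q_i^2},\qquad\cS_i^*\la Q_i^2U_i+\min\Big(N_i,\frac{L_iQQ_iV_i}{K_i}\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry let $i=1$. For $\chi$ primitive modulo $q$, with Gauss sum $\mathfrak g(\chi)$, we have
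\begin{equation}\label{eq:Gauss}
\mathfrak g_\chi(m):=\sums_{c\,(qr)}\chi(c)e\Big(\frac{mc}{qr}\Big)=\mathfrak g(\chi)\sum_{u\mid(m,r)}u\,\mu(r/u)\chi(r/u)\bar\chi(m/u).
\end{equation}
Also $\varphi(d_1)S(m,h;d_1)=\sum_{qr=d_1}\sum^*_{\chi\,(q)}\mathfrak g_\chi(m)\mathfrak g_\chi(h)$. Put $A_u(\chi)=\sum_ma_1(um)\chi(m)m^{-i\tau}$. Then
\[
|F_1|^2\la\sum_{qr=d_1}\ \sum_{u\mid r,\ v\mid(h_1,r)}\frac{u^2v^2}{r^2}\Big|\sums_{\chi\,(q)}c_\chi\,\chi(h_1/v)A_u(\chi)\Big|^2,
\]
where $|c_\chi|\le1$ and $c_\chi$ does not depend on $d_2$ or $x$.

We count the pairs $(d_2,x)$ with $h_1\equiv vh\ (vq)$, for a given $h$. Let $v'=(f,r/v)$. The congruence reads $d_2+d_1x\equiv fvh\ (fvq)$. It fixes $d_2$ modulo $vv'q$, and then leaves at most $v'$ values of $x$. It also forces $vv'\mid d_2$, so that $vv'\le\min(r,2Q_2)$. The count is therefore
\begin{equation}\label{eq:count}
\ll v'+Q_2/(vq).
\end{equation}
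Now sum over $h$ modulo $q$ by orthogonality. The coefficient of $\sum^*_\chi|A_u(\chi)|^2$ is
\[
\ll\frac{u^2v}{r^2}(qvv'+Q_2)\ll(Q_1+Q_2)\frac ur\min(u,Q).
\]
Summing over the multiples $r\asymp Q_1/q$ of $u$, we obtain
\begin{equation}\label{eq:chars}
\cS_1\la\sum_{u\le2Q_1}\min(u,Q)\sum_{q\le2Q_1/u}\ \sums_{\chi\,(q)}\int_{J_1}|A_u(\chi)|^2\dd\tau.
\end{equation}
By Gallagher's large sieve \cite{Ga}, the inner average of a polynomial of length $N$ is $\ll(Q_1/u)^2U_1+N$ times its squared $\ell^2$-norm. This gives (i).

In (ii) put $u'=u/(u,\beta)$. By Mellin inversion, $A_u(\chi)$ is $\la u'^{-1/2}$ times a short average of $|L(\frac12+i\tau,\chi)|^2$. The pole for $q=1$ is negligible, as $|\tau|\asymp T$. The approximate functional equation and the large sieve bound the resulting fourth moment by $\la(Q_1/u)^2U_1+Q_1T/u$. Since $\sum_u1/u'\la1$, we get (ii).

In (iii) the two claims of negligibility follow by integration by parts. The mean of $S(\alpha k\ell,h;d)$ over $k$ is the Ramanujan sum $c_d(h)$ if $d\mid\alpha\ell$, and is $0$ otherwise. Hence
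\[
F_1^0\la|c_{d_1}(h_1)|\,(K_1L_1)^{1/2}(d_1,\alpha)/d_1.
\]
By \eqref{eq:count} with $q=1$ we have $\sum_{d_2,x}|c_{d_1}(h_1)|^2\la QQ_2$. Also $\sum_{d_1}(d_1,\alpha)^2\la\alpha Q_1$. This proves the bound for $\cS_1^0$. Together with (i) it gives the first bound for $\cS_1^*$.

Finally, \eqref{eq:chars} holds for $\cS_1^*$ with the zero frequency removed from each $A_u$. Put $u'=u/(u,\alpha)$, and split according to $u_1=(u',\ell)$. Then $u_2=u'/u_1$ divides $k$. So $A_u$ is $u'^{-1/2}$ times a sum of $\la1$ products of two factors. One is a polynomial of length $L_1/u_1$. The other is a smooth character sum of length $K_1/u_2$ with its polar term removed.

By the functional equation of $L(s,\chi)$, the second factor is bounded by a short average of polynomials $|\sum\chi(k)k^{-1/2-i\tau}|$ of length $\la(Q_1/u)V_1u_2/K_1$. The large sieve now gives
\[
\cS_1^*\la\sum_{u\le2Q_1}\frac{\min(u,Q)}{u'}\Big(\frac{Q_1^2U_1}{u^2}+\frac{L_1Q_1V_1u'}{uK_1}\Big)\la Q_1^2U_1+\frac{L_1QQ_1V_1}{K_1}.\qedhere
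\]
\end{proof}

\section{The mollified second moment}\label{sec:second}

Let $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\cG(z)=\prod_{k,\pm}\Gamma_{\mathbb R}(\frac12+z\pm it_k)/\Gamma_{\mathbb R}(\frac12\pm it_k)$. On the support of $g_0$ we have, with a negligible error,
\begin{equation}\label{eq:AFE2}
|L(\thf,\pi)|^2=\frac1{\pi i}\int_{(2)}\sum_{k_1,k_2}\frac{\lambda(k_1)\bar\lambda(k_2)}{(k_1k_2)^{1/2+z}}\,\cG(z)e^{z^2}\frac{\dd z}z.
\end{equation}
This holds for Eisenstein series too, since their poles have $|\Im z|\asymp T$. Only $|\Im z|\la1$ matters, and there $g=g_0\cG(z)T^{-3z}$ is a weight.

Write $w\prod_{p\le Z}|L_p(\frac12,\pi)|^{-2}$ as a fixed linear combination of products $\lambda(a_0)\bar\lambda(b_0)$. Apply Lemma \ref{lem:Hecke} to the tuples $(a_0,k_1,\ell_1)$ and $(b_0,k_2,\ell_2)$. Denote the divisors of $k_1,\ell_1,k_2,\ell_2$ by $r_k,r_\ell,s_k,s_\ell$, and absorb what is left of $a_0,b_0$ into $\alpha,\beta$. We may assume $r_ks_k\le T^4$. Then apply \eqref{eq:KTF}.

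For the Kloosterman terms we divide out the divisors and localize smoothly to $k_i\asymp K_i$, and dyadically to $\ell_i\asymp L_i$. We let $K_i$ run over all powers of $2$ in $[T^{-C},T^C]$, including those whose range contains no integer. We obtain sequences as in Lemma \ref{lem:sieve}(iii), with $N_1=\alpha K_1L_1$ and $N_2=\beta K_2L_2$, multiplied by $O(|\gamma|(rs)^{-1/2})$.

Except in \S\,\ref{sec:zero}, we discard $r_ks_kK_1K_2>T^{3+\ve}$ by moving $z$ to the right, and otherwise take $\Re z=\ve$. Since $r_k\mid c_1$ and $s_k\mid c_2$, we have $\alpha\beta\ll r_\ell s_\ell$ and $\alpha^2\beta\ll r_\ell^2s_\ell s_k$, and symmetrically. Hence
\begin{equation}\label{eq:lengths}
L_i\ll L,\qquad\alpha\beta L_1L_2\ll L^2,\qquad(\alpha L_1+\beta L_2)N_1N_2\la T^3L^3.
\end{equation}

\subsection{The diagonal term}

We first record a consequence of the prime number theorem.

\begin{lemma}\label{lem:Mobius}
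Let $\Pi=\Pi_0(z)\prod_{p\mid\ell_1\ell_2}\Pi_p(z)$, where $\Pi_p$ depends on $\ell_1,\ell_2$ only through which of them $p$ divides. Suppose that all factors are holomorphic and uniformly bounded in $0<\Re z\le\frac14$. Suppose also that $\Pi_p=p^{z-1/2}+O(1/p)$ when $p$ divides only one of $\ell_1,\ell_2$. Then
\[
\int_{(1/4)}\zeta(1-2z)\cG(-z)\sum_{\ell_1,\ell_2}\frac{x_{\ell_1}x_{\ell_2}}{(\ell_1\ell_2)^{1/2}}\,\Pi\,e^{z^2}\frac{\dd z}z=o(1).
\]
\end{lemma}

\begin{proof}
Write $\ell_i=c\ell_i'$ with $c=(\ell_1,\ell_2)$. The terms with $\ell_1',\ell_2'\le T^{1/2}$ contribute $\la T^{-3/4}T^{1/4}$. For the others, say those with $\ell_1'>T^{1/2}$, move to $\Re z=1/\log T$. The summand in $\ell_1'$ is a smooth function times $\mu(\ell_1')\prod_{p\mid\ell_1'}(1+O(p^{-1/2}))$, restricted to $(\ell_1',c\ell_2')=1$ and to primes $p>Z$. This arithmetic function is $\mu*b$ with $\sum|b(n)|n^{-2/3}\ll d(c\ell_2')$. So the prime number theorem saves $\exp(-c_0\sqrt{\log T})$ for some $c_0>0$. The other sums lose only a power of $\log T$.
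\end{proof}

The diagonal term is obtained by replacing Hecke eigenvalues by their Sato--Tate means. By \eqref{eq:Hecke} and orthonormality, it is the $g_0\dd\mathfrak m$-integral of
\[
\frac1{\pi i}\int_{(2)}w_0(z)\prod_{p>Z}(1-p^{-1-2z})^{-1}\sum_d\frac{y_d(z)^2}d\,\cG(z)e^{z^2}\frac{\dd z}z,\qquad y_d(z)=\mu(d)\sum_\ell\frac{x_{d\ell}}{\ell^{1+z}}.
\]
Here $w_0$ is holomorphic and bounded in $\Re z\geq-\frac14$, and $w_0(0)=\langle w\rangle$. Move to $\Re z=-\frac14$. After $z\mapsto-z$ the new integral is $o(1)$ by Lemma \ref{lem:Mobius}, the local factors being $p^{z-1/2}$ and $1+p^{2z-1}$.

It remains to compute the residue at $0$. Let $q_0=\prod_{p\le Z}p$. For squarefree $q=dq_0$ with $d\le L$, the classical zero-free region gives
\[
y_d(0)\log L=\frac q{\varphi(q)}+O(\mathcal E),\qquad y_d'(0)\log L=\frac q{\varphi(q)}\Big(\log\frac Ld+O(\log\log3q)\Big)+O(\mathcal E),
\]
where $\mathcal E=\prod_{p\mid q}(1+p^{-1/2})\exp(-c_0\sqrt{\log(L/d)})$. Moreover $\cG'(0)=3\log T+O(1)$, and
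\[
\sum_{d\le x,\ (d,q_0)=1}\frac{\mu^2(d)d}{\varphi(d)^2}\sim\frac{\varphi(q_0)}{q_0}\prod_{p>Z}\Big(1+\frac1{p(p-1)}\Big)\log x.
\]
Up to $o(1)$, the diagonal term is therefore
\[
\langle w\rangle\frac{\varphi(q_0)}{q_0}\sum_d\frac{3y_d(0)^2\log T+2y_d(0)y_d'(0)}d=\langle w\rangle\Big(\frac3\Lambda+1\Big)\prod_{p>Z}\Big(1+\frac1{p(p-1)}\Big)+o(1).
\]
This is the main term of Proposition \ref{prop:second}.

\subsection{The $w_4$ and $w_5$ terms}

In \eqref{eq:w4}, Lemma \ref{lem:w4} restricts us to $N_1/N_2\approx(dV)^3$ with $V\ga TM$. Apply Poisson summation in $k_1$ modulo $nd$. The zero frequency is negligible, because $|\tau|\asymp V$ is large. The other frequencies are negligible unless
\[
K_1\la N_2dV\approx N_1(dV)^{-2}\la K_1L^2(TM)^{-2},
\]
where we used \eqref{eq:lengths}. This is impossible. So the $w_4$ term is negligible, and by symmetry so is the $w_5$ term.

\subsection{The $w_6$ term: non-zero frequencies}\label{sec:w6}

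Split $F_i=F_i^0+F_i^*$ as in Lemma \ref{lem:sieve}(iii). The bound \eqref{eq:E} applies to each of the four products.

\emph{The product $F_1^*F_2^*$.} Here $K_i\la Q_iV_i$. By \eqref{eq:y} and \eqref{eq:lengths} we get $|y_1y_2|\la L^2V_1V_2$. Since $\kappa\le1/(TM)$, Lemma \ref{lem:w6}(iii) excludes the outer pieces. For an inner piece we have $V_i\asymp T$, $U_1\approx U_2=:U$ and $|y_1|\approx|y_2|\ga T^2$. Thus
\begin{equation}\label{eq:rel}
N_1/N_2\approx(Q_1/Q_2)^3,\qquad Q_1Q_2\la N_1N_2T^{-4}.
\end{equation}
Also $Q_1^3T^6\la N_1^2N_2\la K_1T^3L^3\la Q_1T^4L^3$, and so
\begin{equation}\label{eq:Q1}
Q_1^2\la L^3T^{-2},\qquad N_2(Q_1/Q_2)^2\approx(N_1^2N_2)^{1/3}\la TL^{3/2}.
\end{equation}

By symmetry assume $Q=Q_2$. Put $N_i^\dagger=L_iQ_iQ_2T/K_i$ and $N_i^*=\min(N_i,N_i^\dagger)$. By \eqref{eq:rel} and \eqref{eq:lengths},
\[
(N_1^*)^2\le\alpha L_1^2Q_1Q_2T\la L^4.
\]
We also have
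\[
\frac{N_1^\dagger N_2}{Q_2^2}\approx\alpha L_1^2T\Big(\frac{Q_2}{Q_1}\Big)^2,\qquad\frac{N_1N_2^\dagger}{Q_2^2}\approx\beta L_2^2T\Big(\frac{Q_1}{Q_2}\Big)^3.
\]
The geometric mean with exponents $\frac35$ and $\frac25$ gives $N_1^*N_2^*/Q_2^2\la(\alpha^3\beta^2L_1^6L_2^4)^{1/5}T\ll L^2T$.

From $\kappa\la\min(1/(TM),U/T^2)$ and $U\gg M$ we get $\kappa^2/U\la T^{-3}M^{-1}$ and $\kappa^2/U^2\la T^{-3}M^{-2}$. Inserting everything in \eqref{eq:E}, we find
\begin{align*}
E^2&\la\kappa^2Q_1^2+\frac{\kappa^2}U\Big(N_1^*+\frac{Q_1^2N_2}{Q_2^2}\Big)+\frac{\kappa^2}{U^2}\frac{N_1^*N_2^*}{Q_2^2}\\
&\la\frac{L^3}{T^4M^2}+\frac{L^2+TL^{3/2}}{T^3M}+\frac{L^2}{T^2M^2}\ll T^{-\delta}.
\end{align*}

\emph{The product $F_1^0F_2^*$.} Here $|\tau_1|\la1$, so the piece is outer. Lemma \ref{lem:w6}(i) gives $|\tau_2|\la V_2/M$, and hence $U_i\asymp V_i\asymp T$. Thus $\|\Psi\|\la T^{-2}M^{-1}$ and $|y_1|\approx|y_2|\ga T^2M$. So \eqref{eq:rel} holds, with the improvement $Q_1Q_2\la N_1N_2T^{-4}M^{-2}$. Since $K_2\la Q_2T$, we also have \eqref{eq:Q1} with the indices exchanged. Therefore
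\[
E^2\la\frac1{T^3M^2}\,\frac{N_1Q_2^2}{Q_1^2}\Big(1+\frac{L_2}{K_2}\Big)\la\frac{TL^{3/2}+\beta L_2^2Q_1/Q_2}{T^3M^2}\la\frac{L^{3/2}}{T^2M^2}+\frac{L^4}{T^4M^4}\ll T^{-\delta}.
\]
The product $F_1^*F_2^0$ is symmetric to this one.

\subsection{The $w_6$ term: the zero frequency}\label{sec:zero}

The product $F_1^0F_2^0$ has no power saving, so we compute it; a similar term occurs in \cite{BB1}. Put $a=\alpha\ell_1/r_\ell$ and $b=\beta\ell_2/s_\ell$, in terms of the original variables $\ell_i$. Only $d_1\mid a$ and $d_2\mid b$ contribute, with coefficient
\[
\sigma(f,d_1,d_2)=\sum_xc_{d_1}(h_1)c_{d_2}(h_2).
\]
This does not depend on the signs $\epsilon_i$, so only $\iota_1=\iota_2=0$ survives.

Take $\Re z=\frac14$ and sum over $K_1,K_2$. By Mellin inversion, the integrals over $k_1,k_2$ evaluate $\Psi$ at $s_1=s_2=\frac12-z$. The missing ranges $K_i\notin[T^{-C},T^C]$ are negligible, as one sees by moving to $\Re s_i=\frac14\pm\frac18$. At this point the gamma factors in \eqref{eq:Psi} equal $\Gamma_0(2z)\cG(-z)/\cG(z)$.

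Next move $z$ far to the right. Since $ab\ll L^2\le T^4$, we may there drop the restrictions $D_i\le T^C$ and $r_ks_k\le T^4$. The sum over the moduli becomes
\[
\sum_{f\geq1}\ \sum_{d_1\mid a,\ d_2\mid b}\frac{\sigma(f,d_1,d_2)}{d_1d_2f^{2z}}\Big(\frac{d_1d_2}{ab}\Big)^{1/2-z}=:\zeta(2z)\Theta(a,b).
\]

By the Chinese remainder theorem, $\sigma$ and $\Theta$ are multiplicative. The maps $x\mapsto h_i\bmod d_i$ are injective, so $|\sigma|\le d_1d_2$ by Cauchy's inequality. For powers of one prime with $f>d_1d_2$, we have $\sigma=0$ if $d_1\neq d_2$. If $d_1=d_2$, then $x=-1+h_1f/d_1$ and $h_2\equiv-h_1$, so $\sigma=d_1\varphi(d_1)$. Hence $\Theta(p^i,p^j)$ is entire, and is $\ll(1+i+j)^3$ for $0\le\Re z\le\frac12$. A direct computation gives
\[
\Theta(p,1)=\Theta(1,p)=p^{z-1/2}-p^{-1}+p^{-1-2z}.
\]

Now $\Gamma_0(2z)\zeta(2z)=\zeta(1-2z)$. Moving back to $\Re z=\frac14$, we obtain a constant times the $g_0\dd\mathfrak m$-average of the integral in Lemma \ref{lem:Mobius}, with
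\[
\Pi=\sum\gamma\,(r_ks_k)^{-1/2-z}\,\Theta(a,b).
\]
This is an Euler product with bounded factors. The factor is $1$ at primes $p>Z$ not dividing $\ell_1\ell_2$, because $\lambda(k_1)\bar\lambda(k_2)$ is already a basis element. If $p$ divides only $\ell_1$, then $\lambda(p)^2=\lambda(p^2)+\bar\lambda(p)$ shows that the factor is
\[
\Theta(p,1)+p^{-1/2-z}\Theta(1,p)+O(1/p)=p^{z-1/2}+O(1/p).
\]
The same holds if $p$ divides only $\ell_2$. By Lemma \ref{lem:Mobius} the zero frequency contributes $o(1)$. This proves Proposition \ref{prop:second}.

\section{The mollified first and mixed moments}\label{sec:first}

For $j=1,2$ and $Y\geq1$, the functional equation \eqref{eq:FE} gives, with a negligible error,
\begin{equation}\label{eq:AFE1}
L(\thf,\pi)^j=\frac1{2\pi i}\int_{(2)}\Big(L(\thf+z,\pi)^jY^z+L(\thf+z,\tilde\pi)^jY^{-z}\prod_k\Gamma_0(\thf+z-it_k)^j\Big)e^{z^2}\frac{\dd z}z.
\end{equation}
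We call the two parts the first sum and the dual sum. They have lengths $\la Y$ and $\la T^{3j}/Y$. For $j=1$ we take $Y=T^{7/2}$, so that the dual sum is negligible. For $j=2$ we take
\[
Y=T^6/N,\qquad N=L^2T^\delta=T^{2-\delta}M^2.
\]
In both cases $YL^j\le T^{6-\delta}$. We multiply by $w\cM^j$, and apply Lemma \ref{lem:Hecke} and \eqref{eq:KTF} as before.

\subsection{The diagonal term}

For the first sum we need $\langle wL(\frac12+z,\pi)^j\cM^j\rangle$. The primes $p\le Z$ give a factor equal to $\langle w\rangle$ at $z=0$. For $j=1$ the other primes give $1$, since $\langle\lambda(k)\lambda(\ell)\rangle=0$ unless $k=\ell=1$.

For $j=2$, the mean of $\lambda(k_1)\lambda(k_2)\lambda(\ell_1)\lambda(\ell_2)$ is divisor-bounded, and vanishes unless $k_1k_2\ell_1\ell_2$ is a cube. So the series converges absolutely for $\Re z>-\frac16$, and equals $1+O(Z^{-1/2})$ at $z=0$. Moving to $\Re z=-\frac1{10}$ gives the main terms of Proposition \ref{prop:first}.

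\subsection{The other terms of the first sum}

The indices satisfy $mn^2\la T^{6-\delta}$. So the $w_6$ term is negligible by \eqref{eq:BB9}, and the $w_5$ term is negligible by Lemma \ref{lem:w4}. In the $w_4$ term we localize all variables dyadically. Lemma \ref{lem:w4} leaves only $V\ga TM$ and $d\la T^2/V$.

Expand $S(\bar c,1;d)$ in \eqref{eq:w4} into characters, and sum over $c$ by \eqref{eq:Gauss}. Each $d$ then contributes
\[
\la V^{-3/2}d^{-2}\sum_{q\mid d}q^{1/2}\max_{u\mid nd/q}\ \sums_{\chi\,(q)}\int_{|\tau|\asymp V}|A_u(\chi)|\dd\tau.
\]
Distribute $u$ among the variables, as in the proof of Lemma \ref{lem:sieve}. Then $A_u(\chi)$ is bounded by $\la1$ products of a polynomial of length $O(L^2)$ and a short average of $|L(\frac12+i\tau,\chi)|^j$.

We apply Cauchy's inequality, the mean value theorem, and the bound $\sum^*_\chi\int_{|\tau|\ll V}|L(\frac12+i\tau,\chi)|^4\dd\tau\la qV$ \cite[Theorems 6.4 and 10.1]{Mo}. They show that the sum over $\chi$ is $\la qV+L(qV)^{1/2}$. So the $w_4$ term is
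\[
\la\max_V\sum_{d\la T^2/V}\Big(\frac1{(dV)^{1/2}}+\frac L{dV}\Big)\la\frac{T+L}{TM},
\]
which is a negative power of $T$.

\subsection{The dual sum}\label{sec:dual}

Here $j=2$, and the test function is $N^zg\rho^2$ for a weight $g$. By Lemma \ref{lem:root} only the $w_6$ term remains. The Hecke relations give
\[
L(s,\tilde\pi)^2=\sum_{c,k,n}\frac{\mu(c)d(ck)\bar\lambda(k)\lambda(n)}{(c^3kn^2)^s}.
\]
Fix $c$, and localize to $n\asymp N_0$, so that $k\la N/N_0^2$. Apply Lemma \ref{lem:Hecke} to $(a_0,n,\ell_1,\ell_2)$ and $(b_0,k)$. The divisor of $k$ divides $c_2$, so $\alpha\beta^2\ll r$.

We collect $n,\ell_1,\ell_2$ into the sequence $a_1$. Since $n$ carries the weight $1/n$, we have $\|a_1\|_2^2\la1/N_0$. The sequence $a_2$ is as in Lemma \ref{lem:sieve}(ii). The lengths satisfy $\beta^2N_1\ll N_0L^2$ and $N_2\la\beta N/N_0^2$. Hence $N_1^2N_2\la N^3$ and $N_1N_2^2\la N^3$. As $|y_i|\asymp T^2$, it follows from \eqref{eq:y} that
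\[
Q_1,Q_2\la N/T^2,\qquad N_1(Q_2/Q_1)^2\la N,\qquad N_2(Q_1/Q_2)^2\la N.
\]

Lemma \ref{lem:sieve} gives $\cS_i\la Q_i^2U_i+N_i^*$, with $N_1^*=\min(N_1,L^2)$ and $N_2^*=\min(N_2,Q_2T)$. Whichever of $Q_1,Q_2$ is the smaller, we get $N_1^*Q_2^2/Q^2\la N$ and $N_2^*Q_1^2/Q^2\la N$. Also $\cS_2\la Q_2^2T$. So \eqref{eq:E} and the two bounds of Lemma \ref{lem:root} yield
\[
E^2\la\|\Psi\|^2\Big(U_1U_2\frac{N^2}{T^4}+TN\Big)\la\frac{N^2}{T^4M^4}+\frac N{T^2M^2}\ll T^{-\delta}.
\]
This proves Proposition \ref{prop:first}, and with it Theorem \ref{thm:window}.

\section{Removing the harmonic weights}\label{sec:weights}

By Rankin--Selberg theory and Stade's formula, $\cN_j$ is an absolute constant times $R_j=\operatorname{Res}_{s=1}L(s,\phi_j\times\tilde\phi_j)$. Buttcane and Zhou \cite{BZ} removed this weight from averages of Hecke eigenvalues. In the spirit of \cite{KM}, we shall approximate $R_j$ in mean square by a fixed polynomial $w$. In this section $\theta=1-\delta$, where $\delta>0$ is a new small constant.

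\subsection{A mean square estimate}

\begin{proposition}\label{prop:var}
Let $1\le Y\ll T^{3+\delta}$, and let $W$ be real with $W^{(j)}\ll_j1$. Then
\[
\frac1\cH\sum_j\frac{h_{T,M}(\mu_j)}{\cN_j}\Big|\sum_m\frac{A_j(m,m)}mW\Big(\frac mY\Big)\Big|^2\ll\frac1Y+T^{-1/6+O(\delta)}.
\]
\end{proposition}

\begin{proof}
In this proof $\la$ and $\approx$ may hide a factor $T^{O(\delta)}$. Add the Eisenstein series, open the square, and apply \eqref{eq:KTF} with indices $(m,m)$ and $(n,n)$. The diagonal term is $O(1/Y)$.

In the $w_4$ term put $D_1=dD_2$, so that $md=nD_2$. Lemma \ref{lem:w4} forces $d\la Y/T$. There are $\la Y^2/T$ terms, each $\la Y^{-2}$ by the trivial bound. The $w_5$ term is treated in the same way.

For the $w_6$ term take a piece from Lemma \ref{lem:w6}. Now $U_i\approx V_i$. With $V=\min(V_1,V_2)$ we have $\kappa\approx\min(T^{-2},V^{-1})$. Put $\Delta=\kappa V_1V_2$ and $v=\tau_1-\tau_2$, so that $|v|\la\Delta$. Write $D_i=fd_i$ with $(d_1,d_2)=1$. Localize to $f\asymp F$ and $d_i\asymp Q_i$, and put $D=F^2Q_1Q_2$.

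For fixed $v$, the factor $|y_1|^{-i\tau_1}|y_2|^{i\tau_2}$ is $(mn)^{-iv}(d_1/d_2)^{3i\tau_2}$ times a unimodular number independent of $m,n,\tau_2$. So the sum over $m,n$ separates from the integral $I=\int\Psi\,(d_1/d_2)^{3i\tau_2}\dd\tau_2$, which has length $O(V)$. By the dual form of the mean value theorem for Dirichlet polynomials, the average of $|I|$ over $d_1\asymp Q_1$ is
\begin{equation}\label{eq:I}
\ll V\min(V,Q_1)^{-1/2}\sup|\Psi|.
\end{equation}

Open the Kloosterman sum, and apply Poisson summation in $n$ and $m$. By the second derivative test, each Fourier transform is $\ll(1+|v|)^{-1/2}$. Thus the sum over $m,n$ is $\la(1+|v|)^{-1}$ times the number of $(B_i,C_i)$ and integers $|x_1|,|x_2|\la fd_1d_2(1+|v|)/Y$ with
\[
x_1\equiv\epsilon_2B_1d_2+\epsilon_1B_2d_1,\qquad x_2\equiv B_1'd_2+B_2'd_1\pmod{fd_1d_2}.
\]

Given $x_1$, the pairs $(B_1,B_2)$ are $(b_1+d_1j,\,b_2\pm d_2j)$ with $j$ modulo $f$. Each admits at most $f$ pairs $(C_1,C_2)$, and none unless $f\mid B_1B_2$. This is a quadratic congruence in $j$ with leading coefficient $\pm d_1d_2$. Write $f=f_0f_1$, with $f_0\mid(d_1d_2)^\infty$ and $(f_1,d_1d_2)=1$, and let $f_2^2$ be the largest square dividing $f_1$. Then each $x_1$ arises from $\la ff_0f_2$ terms. The sum of this multiplicity over $f\asymp F$ is $\la F^2$.

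By \eqref{eq:Bprime}, $x_1x_2\equiv\pm fd_2^3\ (d_1)$ and $x_1x_2\equiv\pm fd_1^3\ (d_2)$. So there are $\la1+D(1+|v|)^2/Y^2$ pairs with $x_1x_2\neq0$. If $x_1x_2=0$, then $d_1d_2\mid f$, and hence $fd_1d_2\ll D^{2/3}$. Combining these counts with \eqref{eq:I} and $\Delta\sup|\Psi|\la\kappa^{3/2}$, we bound the contribution of the piece by
\begin{equation}\label{eq:piece}
\la\kappa^{3/2}V\min(V,Q_1)^{-1/2}\,\Xi,\qquad\Xi=1+\frac{D\Delta}{Y^2}+\frac{D^{2/3}}Y.
\end{equation}

Note that $|y_1y_2|\asymp Y^4/D$. For an outer piece we get $D\la Y^4\kappa^2/(V_1V_2)$, and so $\Xi\la1+T^{7/3}V^{-4/3}$. Then \eqref{eq:piece} is $\la T^{-1}$.

For an inner piece we have $V\asymp T$, $\Delta\approx1$ and $D_1\approx D_2\la Y^2/T^2$. So $\Xi\la T^{7/3}$. Counting only $x_1$, we may also replace $\Xi$ by $1+D/(FY)\la TQ_1$. Hence the piece contributes
\[
\la T^{-2}\min(T,Q_1)^{-1/2}\min(T^{7/3},TQ_1)\le T^{-1/6}.\qedhere
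\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:natural}}

A comparison of Euler factors gives
\[
\sum_m\frac{|\lambda(m)|^2}{m^s}=L(s,\pi\times\tilde\pi)\prod_pN_p(p^{-s}),\qquad N_p(u)=(1-u^3)^2-|\lambda(p)|^2u^2(1-u)^2.
\]
For cusp forms, unitarity and the Kim--Sarnak bound \cite{Kim} give $|\lambda(p)|\le p^{5/14}+1+p^{-5/14}$. So the product converges uniformly for $\Re s\geq\frac9{10}$. Moreover $0<N_p(1/p)\le1$, and $\prod_pN_p(1/p)^{-1}$ is a uniform limit of continuous functions of finitely many $\lambda(p)$.

Let $R_j'=R_j\prod_pN_p(1/p)$ and $Y_1=T^{3+\delta}$, and fix a real $W$ with $\int W=1$. For $\|\mu_j\|\ll T$ the convexity bound \cite{Li} gives $L(s,\phi_j\times\tilde\phi_j)\la T^{3/10}|s|^{O(1)}$ on $\Re s=\frac9{10}$. By a contour shift and \eqref{eq:Hecke},
\[
R_j'+o(1)=\frac1{Y_1}\sum_m|A_j(1,m)|^2W\Big(\frac m{Y_1}\Big)=\sum_m\frac{A_j(m,m)}mW_1\Big(\frac m{Y_1}\Big).
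\]
Here $W_1(y)=y\sum_{c\geq1}W(cy)$ is smooth on $[0,\infty)$ and compactly supported, with $W_1(0)=1$.

Apply Proposition \ref{prop:var} to the dyadic parts of this sum with $Y\geq Y_0$. In the harmonic $L^2$-norm, $R_j'$ is then within $O(Y_0^{-1/2})+o(1)$ of a fixed polynomial in the $\lambda(p),\bar\lambda(p)$ with Sato--Tate mean $1$. So $R_j$ is approximated arbitrarily well by a continuous function of finitely many $\lambda(p)$. Since $R_j\geq R_j'>0$, we may take this function non-negative. By Weierstrass' theorem we may take it to be the square $w$ of a real polynomial, and then $\langle w\rangle\geq\frac12$. Now \eqref{eq:vanish} and \eqref{eq:mass} give
\begin{equation}\label{eq:unweighted}
\sum_{L(\frac12,\phi_j)\neq0}h_{T,M}(\mu_j)\geq(c_\theta-o(1))\sum_jh_{T,M}(\mu_j),\qquad\sum_jh_{T,M}(\mu_j)\gg T^3M^2.
\end{equation}

Let $\Omega'$ be a finite union of closed squares in the interior of $\Omega$, lying in one open Weyl chamber and avoiding the lines $t_k=0$. Integrate \eqref{eq:unweighted} over $t_0\in T\Omega'$. For $\|t-t_0\|\le M\log T$ we have $h_{T,M}(it)\sim\exp(-2\|t-t_0\|^2/M^2)$. So, after division by a constant times $M^2$, the integrated weight is at most $1+o(1)$. It equals $1+o(1)$ on dilates of compact subsets of the interior of $\cW\Omega'$, and it is negligible outside $T\Omega$.

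A unit ball at height $O(T)$ contains $\Im\mu_j$ for $O(T^3)$ indices $j$ \cite[Proposition 4.5]{LM}. Hence the forms that we miss are an arbitrarily small proportion when $\cW\Omega'$ nearly exhausts $\Omega$. The lower limit in Theorem \ref{thm:natural} is therefore at least $c_{1-\delta}$. Letting $\delta\to0$ gives $4/7$. \qed

\begin{thebibliography}{99}

\bibitem{BB1} V.~Blomer and J.~Buttcane. On the subconvexity problem for $L$-functions on GL(3). arXiv:1504.02667.

\bibitem{BB2} V.~Blomer and J.~Buttcane. Global decomposition of GL(3) Kloosterman sums and the spectral large sieve. arXiv:1512.01152.

\bibitem{BFG} D.~Bump, S.~Friedberg and D.~Goldfeld. Poincar\'e series and Kloosterman sums for $SL(3,\mathbb Z)$. {\em Acta Arith.} 50:31--89, 1988.

\bibitem{Bu} J.~Buttcane. The spectral Kuznetsov formula on $SL(3)$. {\em Trans. Amer. Math. Soc.} 368:6683--6714, 2016.

\bibitem{BZ} J.~Buttcane and F.~Zhou. Plancherel distribution of Satake parameters of Maass cusp forms on $GL_3$. arXiv:1611.01253.

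\bibitem{Ga} P.~X.~Gallagher. A large sieve density estimate near $\sigma=1$. {\em Invent. Math.} 11:329--339, 1970.

\bibitem{HLX} B.~Huang, S.~Liu and Z.~Xu. Mollification and non-vanishing of automorphic $L$-functions on GL(3). arXiv:1704.00314.

\bibitem{IS} H.~Iwaniec and P.~Sarnak. The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros. {\em Israel J. Math.} 120:155--177, 2000.

\bibitem{Kim} H.~Kim. Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$, with Appendix 2 by H.~Kim and P.~Sarnak. {\em J. Amer. Math. Soc.} 16:139--183, 2003.

\bibitem{KN} E.~M.~K{\i}ral and M.~Nakasuji. Parametrization of Kloosterman sets and $SL_3$-Kloosterman sums. {\em Adv. Math.} 403, 2022.

\bibitem{KM} E.~Kowalski and P.~Michel. The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions. {\em Duke Math. J.} 100, 1999.

\bibitem{LM} E.~Lapid and W.~M\"uller. Spectral asymptotics for arithmetic quotients of $SL(n,\mathbb R)/SO(n)$. {\em Duke Math. J.} 149:117--155, 2009.

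\bibitem{Li} X.~Li. Upper bounds on $L$-functions at the edge of the critical strip. {\em Int. Math. Res. Not.} 2010, 727--755.

\bibitem{MV} P.~Michel and J.~VanderKam. Non-vanishing of high derivatives of Dirichlet $L$-functions at the central point. {\em J. Number Theory} 81:130--148, 2000.

\bibitem{Mo} H.~L.~Montgomery. {\em Topics in Multiplicative Number Theory}. Lecture Notes in Math. 227, Springer, 1971.

\bibitem{PRV} K.~R.~Parthasarathy, R.~Ranga Rao and V.~S.~Varadarajan. Representations of complex semi-simple Lie groups and Lie algebras. {\em Ann. of Math.} 85:383--429, 1967.

\bibitem{SW} Q.~Sun and H.~Wang. A zero-density estimate for $L$-functions associated with GL(3) Hecke--Maass cusp forms. arXiv:2412.02416.

\bibitem{WW} H.~Wang and S.~Wang. Non-vanishing of central $\mathrm{GL}_3$ $L$-values in the level aspect. arXiv:2611.17891.

\bibitem{Y} M.~Young. Bilinear forms with $GL_3$ Kloosterman sums and the spectral large sieve. arXiv:1505.02150.

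\end{thebibliography}
\end{document}
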